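# Approximating the Permanent in Polylogarithmic Parallel Time Beyond the Jerrum–Sinclair Ratio

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give randomized parallel algorithms, on polynomially many processors, for approximating the permanent of a nonnegative matrix and sampling perfect matchings. The main step is a counting analogue of one phase of the Hungarian method: a row and a column with arbitrary weights can be added in polylogarithmic time. This gives a $1\pm\varepsilon$ approximation in polylogarithmic time for classes in which near-perfect matchings outnumber perfect ones exponentially. For a 0-1 matrix, the time is at most the logarithm of the ratio of Bregman's bound to the permanent, up to polylogarithmic factors. For every nonnegative matrix and every constant $c$, we also approximate the permanent within $\exp(O(n/\log^c n))$ in polylogarithmic time. We do not obtain a $1\pm\varepsilon$ approximation for every matrix in this time.

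## 1. The Problem.

View a nonnegative $n\times n$ matrix $W$ as a weighted bipartite graph. The weight $w(M)$ of a matching is the product of its entries, and $\operatorname{per}(W)$ is the total weight of the perfect matchings.

Huber [9] sampled perfect matchings of a 0-1 matrix $A$ by acceptance/rejection. His running time is governed by the ratio of a Bregman-type upper bound to $\operatorname{per}(A)$. The method of Jerrum and Sinclair [11] is governed instead by the ratio of near-perfect to perfect matchings, and Huber asked how the two ratios are related. Sequentially, neither is now an obstacle. Every permanent can be approximated in polynomial time [12], indeed in $\tilde O(n^3)$ time [3]. Exact sampling is also polynomial [6], and approximate counting extends to general graphs [19, 16].

Much less is known in parallel. A perfect matching can be found in RNC [13, 18], but following a trajectory of the standard Markov chain is P-complete [21]. Parallel algorithms for matchings of all sizes are studied in [7, 17], and for planar perfect matchings in [1]. We know of no published polylogarithmic-time approximation scheme for the permanent, even when the Jerrum–Sinclair ratio is polynomial. When that ratio is exponential there is a second difficulty: the algorithms of [12, 3] learn exponentially large correcting weights through a long sequence of small changes. Our main step moves such weights over an exponential range in $O(\log N)$ rounds.

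Here and below, entries are rational, and $N$ is a power of 4 exceeding $n$, the input length, $1/\varepsilon$ and a large constant. We assume that the permanent is positive, which can be tested by [18]. All algorithms are randomized and use $N^{O(1)}$ processors. To *solve* $W$ means to do both of the following:

- estimate $\operatorname{per}(W)$ within a factor $1\pm\varepsilon$, with probability at least $1-\varepsilon$;
- sample within total variation distance $\varepsilon$ of the distribution $w(M)/\operatorname{per}(W)$ on perfect matchings.

Let $Z(W)$ be the total weight of the matchings of all sizes, and put $\mu_W(M)=w(M)/Z(W)$. Let $\kappa(W)$ be the expected number of unmatched rows under $\mu_W$.

**Theorem 1.** *Fix $c$. A matrix $W$ with entries at most $N^c$ can be solved in expected time $(1+\kappa(W))(\log N)^{O(1)}$.*

One may first multiply $W$ by a polynomial to reduce $\kappa$. In Section 3.4 we show that the logarithm of Huber's ratio then bounds $\kappa$.

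For a set $S$ containing equally many rows and columns, define the *hole weight*
$$h(S)=\operatorname{per}(W-S)/\operatorname{per}(W).$$
We write $h(u,v)$ when $S$ consists of a row $u$ and a column $v$. Call $W$ *$b$-good* if all $w_{uv}$ and all $h(u,v)$ are at most $N^b$, and *good* if it is 1-good. For constant $b$ this is the Jerrum–Sinclair condition.

An *elimination tree* for $A$ is a rooted tree of square submatrices with positive permanent. Its root is $A$, and each node is of one of three kinds:

1. a leaf, which is $c$-good or $1\times1$;
2. a matrix that is block triangular after permuting rows and columns, whose children are its diagonal blocks;
3. a matrix with one child, obtained by deleting a row and a column.

**Theorem 2.** *Fix $c$. A nonnegative matrix with a given elimination tree of height $k$ can be solved in time $(1+k)(\log N)^{O(1)}$.*

For example, let $a_{ij}=0$ for $|i-j|>s$, with the other entries arbitrary. Find a perfect matching, delete the middle $2s+1$ rows and their partners, and recurse on the two remaining blocks. This tree has height $O((s+1)\log n)$. Another example is a $c$-good matrix bordered by $k$ arbitrary rows and columns.

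**Theorem 3.** *For every nonnegative matrix $A$ and every $\gamma\in[1/N,1/4]$, one can estimate $\ln\operatorname{per}(A)$ within $O(1+\gamma n\log^2N)$, with probability at least $1-1/N$, in time $\gamma^{-3}(\log N)^{O(1)}$.*

Taking $\gamma=(\log N)^{-c-2}$ gives the factor in the abstract. For comparison, deterministic sequential algorithms gave the factor $e^n$ in [15] and reached subexponential factors only recently [14]; see also [4].

### 1.1. Switching Inequalities.

The union of two matchings consists of isolated vertices, doubled edges, alternating cycles and alternating paths. *Swapping* a component exchanges the edges of the two matchings on it. This is an involution that preserves the product of their weights. The following inequalities are of a standard kind [8, 12, 2].

**Lemma 1.** *For rows $u,x$ and columns $v,y$:*

*(a) $h(S)$ is at most the sum, over pairings of the rows of $S$ with its columns, of the product of the $h(u,v)$ over the pairs. Hence $Z(W)\le\operatorname{per}(W)\exp\big(\sum_{u,v}h(u,v)\big)$.*

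*(b) $h(x,v)\,w_{uv}\,h(u,y)\le 2h(x,y)$.*

*(c) Consider pairs $(M,M')$ with $M$ perfect and $M'$ missing exactly $u$ and $v$. Give each pair the weight $w(M)w(M')/\operatorname{per}(W)^2$. The pairs whose $u$–$v$ path uses $xy$ as an edge of $M'$ have total weight at most $h(u,y)\,w_{xy}\,h(x,v)$.*

*Proof.* (a) Take a perfect matching and one missing exactly $S$, and swap the path from a fixed row $u\in S$. This gives $h(S)\le\sum_{v\in S}h(u,v)h(S-u-v)$. Iterate, and then sum over $S$.

(b) Note that $w_{uv}h(u,v)\le1$, since it is the probability that a random perfect matching contains $uv$. This settles the cases $x=u$ and $y=v$. Otherwise take matchings missing $\{u,y\}$ and $\{x,v\}$, and swap the path from $u$. It ends at $y$ or at $x$, so
$$h(u,y)h(x,v)\le h(\{u,v,x,y\})+h(u,v)h(x,y).$$
Multiply by $w_{uv}$ and use $w_{uv}h(\{u,v,x,y\})\le h(x,y)$.

(c) The path from $u$ reaches $y$ just before $x$. Delete $xy$ from $M'$ and swap the part from $u$ to $y$. This is an injection into the pairs missing $\{u,y\}$ and $\{x,v\}$. ∎

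## 2. The algorithm.

A *scaling* multiplies rows and columns by positive numbers. It changes the permanent by a known factor and preserves the distribution on perfect matchings. The algorithm has two parts: a sampler that solves good matrices, and a procedure that uses the sampler to find a good scaling.

Call a subroutine *fast* if, for every fixed $C$, it can be run in time $(\log N)^{O(1)}$ with failure probability, or total variation error, at most $N^{-C}$.

### 2.1. Sampling Matchings of All Sizes.

Suppose the entries of $W$ are at most $N^c$. Let $\mu_j=\mu_{(5/6)^jW}$.

A *crossover* takes matchings $M$ and $M'$ at levels $j$ and $j+1$, and resamples them from $\mu_j\otimes\mu_{j+1}$ conditioned on their multiset union. The components are resampled independently. On a path with an odd number of edges, $M$ receives the larger half with probability $6/11$. Every other component is swapped with probability $1/2$. This takes polylogarithmic time by pointer jumping.

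Crossovers of matchings go back to Rabinovich, Sinclair and Wigderson [20], and exchanges of cycles between two matchings are central to [19].

Put $r=\lceil\ln\ln N\rceil$ and $T=\lceil C'20^r\ln N\rceil$, where $C'$ is a large constant. Let $J=O(\log N)$ be the least nonnegative multiple of $r$ with $(5/6)^J\sum_e w_e\le1/2$.

> **Sample**$(j)$
>
> If $j=J$, run $O(\log N)$ parallel trials. Each trial selects every edge $e$ independently with odds $(5/6)^Jw_e$. Return the first trial that is a matching.
>
> Otherwise:
> 1. Make $T$ independent parallel calls to Sample$(j+r)$.
> 2. Let $M_j,\dots,M_{j+r-1}$ be empty.
> 3. Perform $T$ sweeps. In each sweep, let $M_{j+r}$ be the next unused result of step 1, and cross $M_i$ with $M_{i+1}$ for $i=j,\dots,j+r-1$ in that order.
> 4. Return $M_j$.

### 2.2. Adding a Row and a Column.

Let $B$ be good. Let $B'$ be $B$ with an extra row $u_0$ and an extra column $v_0$, where $\operatorname{per}(B')>0$. Below, $w$ denotes the entries of $B'$ and $h$ the hole weights of $B$. The procedure keeps these bounded while it raises
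$$\rho=\frac{\operatorname{per}(B')}{\operatorname{per}(B)}=w_{u_0v_0}+\sum_{u,v\in B}w_{uv_0}\,h(u,v)\,w_{u_0v}.\tag{1}$$

> **Augment**
>
> Scale down $u_0$ and $v_0$ until their entries are at most $N$. Then repeat the following $O(\log N)$ times.
> 1. Build a digraph on the rows and columns. Each nonzero entry $w_{uv}$ gives an arc $v\to u$ of length $\lceil 2-\log_Nw_{uv}\rceil$.
> 2. Using estimates of $h$, add arcs $u\to v$ of length 1. Include all pairs with $h(u,v)\ge N^{-22}$, and no pair with $h(u,v)<N^{-23}$.
> 3. Let $D$ be the distance from $v_0$ to $u_0$, and put $d(z)=\min(D,\operatorname{dist}(v_0,z))$.
> 4. Multiply each row $u$ by $N^{d(u)/2}$ and each column $v$ by $N^{-d(v)/2}$.
> 5. Make $B$ good again by Lemma 5, applying the same factors in $B'$. Divide $u_0$ and $v_0$ by a fixed power of $N$, so that their entries are at most $N$.

This resembles the potential update of the Hungarian method. The difference is that $h$ is known only through samples, which cannot measure exponentially small hole weights. We must show that step 4 does not make those weights large.

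## 3. Analyzing the algorithm.

### 3.1. Crossovers Contract Entropy.

Write $\mathrm{KL}$ for relative entropy, and let $\phi(p,q)=p\ln(p/q)$ with $\phi(0,q)=0$.

Take a finite rooted tree whose leaves carry masses $p\ge0$ and $q>0$. Extend the masses to internal nodes by summation. For a set $X$ of internal nodes, put
$$\Gamma_X(p,q)=\sum_{z\in X}\Big(\sum_{z'\text{ child of }z}\phi(p_{z'},q_{z'})-\phi(p_z,q_z)\Big).$$
Each summand is nonnegative, because $\phi$ is convex and homogeneous. We write $\Gamma$ when $X$ contains all internal nodes. For probability distributions $\Gamma(p,q)=\mathrm{KL}(p\|q)$, and the sum above is the chain rule.

**Lemma 2.** *Let $g$ be a function on the leaves that takes only the values $1$ and $s$, where $5/6\le s\le6/5$. Then*
$$\Gamma_X(p,q)\le3\,\Gamma_X(gp,gq)+\tfrac2{25}\Gamma(p,q),\qquad \Gamma(gp,gq)\le\tfrac65\Gamma(p,q).$$

*Proof.* We have
$$\Gamma(p,q)=\inf_{m>0}\sum_{\text{leaves}}\big[p\ln(p/(mq))-p+mq\big].$$
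Every term is nonnegative, so the second inequality follows.

For the first, split each mass into a part $a$, from the leaves with $g=1$, and a part $b$, from the other leaves. We claim that
$$\Psi=3\phi(p_a+sp_b,\,q_a+sq_b)-\phi(p_a+p_b,\,q_a+q_b)+\tfrac2{25}\big[\phi(p_a,q_a)+\phi(p_b,q_b)\big]$$
is convex on the positive orthant. Along a line, the second derivative of $\phi(p,q)$ is $p\,(p'/p-q'/q)^2$. Let $\tilde z,z,x_a,x_b$ be the values of $p'/p-q'/q$ for the four terms of $\Psi$, in order. Put
$$p=p_a+p_b,\quad \alpha=\frac{p_b}{p},\quad \beta=\frac{q_b}{q_a+q_b},\quad y=\frac{q_b'}{q_b}-\frac{q_a'}{q_a},$$
and let $F=1+(s-1)\alpha$ and $G=1+(s-1)\beta$. Direct calculation gives
$$z=(1-\alpha)x_a+\alpha x_b+(\alpha-\beta)y,\qquad
\tilde z=\frac{1-\alpha}{F}x_a+\frac{s\alpha}{F}x_b+\frac{s(\alpha-\beta)}{FG}y.$$
Eliminating $y$, we get
$$z=\frac{FG}{s}\tilde z+\Big(1-\frac Gs\Big)(1-\alpha)x_a+(1-G)\alpha x_b.$$
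Both $F$ and $G$ lie between $1$ and $s$. Hence $|1-G|$ and $|1-G/s|$ are at most $1/5$, and $2FG^2/s^2\le3$. By Cauchy–Schwarz,
$$pz^2\le3Fp\,\tilde z^2+\tfrac2{25}(p_ax_a^2+p_bx_b^2).$$
Since $Fp=p_a+sp_b$, this proves the claim.

Being convex and homogeneous, $\Psi$ is subadditive. Zero masses are covered by adding a common small number to all four arguments and taking a limit. Apply subadditivity at each node of $X$ to obtain
$$\Gamma_X(p,q)\le3\Gamma_X(gp,gq)+\tfrac2{25}\big[\Gamma_X(p_a,q_a)+\Gamma_X(p_b,q_b)\big].$$
Extend the last two sums to all internal nodes. They then telescope, and subadditivity of $\phi$ at the root bounds their total by $\Gamma(p,q)$. ∎

Let $\pi=\mu_j\otimes\mu_{j+1}$. Call a distribution $P$ on pairs *swap invariant* if the density $P/\pi$ is unchanged by swapping any component. The output of a crossover is always swap invariant.

**Lemma 3.** *If $P$ is swap invariant and has first marginal $P_1$, then*
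$$\mathrm{KL}(P_1\|\mu_j)\le\tfrac{19}{20}\mathrm{KL}(P\|\pi).$$

*Proof.* We show by induction on the number of vertices that, for every graph and every distribution $\nu$ on its matchings,
$$\mathrm{KL}(P\|Q)\ge\tfrac1{20}\mathrm{KL}(P\|\pi),\qquad\text{where }Q=\nu\otimes\mu_{j+1}.\tag2$$
The lemma is the case $\nu=P_1$, in which the left side equals $\mathrm{KL}(P\|\pi)-\mathrm{KL}(P_1\|\mu_j)$.

We may assume that the left side of (2) is finite. Fix a vertex $u$. Let $K$ be its component in the union, together with the assignment of its edges to $M$ and $M'$.

Given $K$, the three laws have the same form on the remaining graph. The law $\pi$ is the product of the two matching distributions, $Q$ is a product with the same second factor, and $P$ is swap invariant. By the chain rule and induction, it suffices to show $E\ge H/20$, where
$$E=\mathrm{KL}(P_K\|Q_K),\qquad H=\mathrm{KL}(P_K\|\pi_K)$$
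compare the laws of $K$.

Consider the following decision tree for an ordered pair of matchings. Ask the first matching for the partner of $u$. Then ask the matchings alternately for the partner of the newest vertex, until there is none or the walk returns to $u$. If it does not return, start again from $u$ with the second matching. The leaf reached determines the component. Let $X$ be the set of nodes that query the first matching, and $Y$ the set that query the second.

Run the tree on $(M,M')$, and let $p$ and $q$ be the leaf distributions under $P$ and $\pi$. Then $H=\Gamma_X(p,q)+\Gamma_Y(p,q)$. A query to $M'$ has the same conditional law under $Q$ as under $\pi$. The chain rule therefore gives
$$E\ge\Gamma_Y(p,q).$$

Now run the tree on $(M',M)$. The event of reaching a given leaf is the earlier event with the component swapped. By swap invariance, the leaf distributions are now $gp$ and $gq$. Here $g=(5/6)^{a-b}$, where $a$ and $b$ count the edges of the first and second matching at that leaf. This time the nodes of $X$ query $M'$, so
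$$E\ge\Gamma_X(gp,gq).$$

Since $|a-b|\le1$, the function $g$ is a product of two functions of the kind in Lemma 2. Applying that lemma twice gives
$$\Gamma_X(p,q)\le9\Gamma_X(gp,gq)+\tfrac2{25}\big(1+\tfrac{18}5\big)H\le9E+\tfrac25H.$$
Thus $H\le10E+\frac25H$, and $E\ge H/20$. ∎

### 3.2. Good Matrices.

**Lemma 4.** *Fix $b$ and $C$. If the entries of $W$ are at most $N^b$, there are fast algorithms that sample from $\mu_W$ and estimate $Z(W)$ within a factor $1\pm N^{-C}$. If $W$ is $b$-good, there are fast algorithms that solve $W$ and estimate every $h(u,v)$ within an additive $N^{-C}$.*

*Proof.* In Sample$(J)$, each trial is a matching with probability at least $e^{-1/2}$. Conditioned on this, it has law $\mu_J$.

Consider a call with $j<J$, and suppose first that its recursive calls are exact. Let $H$ be the relative entropy of $(M_j,\dots,M_{j+r-1})$ with respect to $\mu_j\otimes\dots\otimes\mu_{j+r-1}$ before a sweep. Appending the fresh $M_{j+r}$ does not change the relative entropy of the whole state, and crossovers do not increase it.

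Let $H_i$ be the relative entropy of the first $i$ matchings after the $i$th crossover, with $H_0=0$. That crossover leaves the first $i-1$ matchings untouched. Apply Lemma 3 conditionally on them. The chain rule gives
$$H_i-H_{i-1}\le\tfrac{19}{20}(H-H_{i-1}).$$
Hence $H-H_i\ge(H-H_{i-1})/20$, and so $H_r\le(1-20^{-r})H$.

Initially $H\le r\ln Z(W)\le N^2$, so after $T$ sweeps $H\le N^{2-C'}$. By Pinsker's inequality, the call has total variation error at most $N^{1-C'/2}$.

For large $N$ we have $T\le200^r$. The recursion therefore makes $O(200^J)=N^{O(1)}$ calls, with an exponent independent of $C'$. The errors of the calls add, and a large $C'$ makes their sum as small as required. The longest chain of dependent crossovers has length $JT=(\log N)^{O(1)}$.

To estimate $Z$, put $\lambda=1-1/N$ and note that
$$Z(\lambda^{i+1}W)/Z(\lambda^iW)=\mathbb E_{\mu_{\lambda^iW}}\lambda^{|M|}\in[1/4,1].$$
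After $O(N\log N)$ such factors, the remaining partition function is within any desired inverse polynomial of 1. Estimate all the factors in parallel from polynomially many samples.

If $W$ is $b$-good, multiply it by $N^{b+2}$. By Lemma 1(a), a sample is then perfect with probability at least $1/e$. The permanent is $Z$ times this probability. The hole weight $h(u,v)$ is the probability of missing exactly $u$ and $v$, divided by the probability of being perfect. Parallel sampling gives all the remaining claims. ∎

Scalings that make hole weights small also appear in [3]. We need one that controls the entries at the same time.

**Lemma 5.** *Every matrix with positive permanent has a scaling with $h(u,v)\le1$ and $w_{uv}\le8$ for all $u,v$. For fixed $b$, a fast algorithm makes a $b$-good matrix good, using factors that are powers of 2 between $N^{-O(1)}$ and $N^{O(1)}$.*

*Proof.* Let the matrix be $b$-good. Expanding the permanent along a row or a column shows that each row and each column of $h$ has an entry at least $N^{-b-1}$. Compute $\hat h$ with $h\le\hat h\le h+N^{-3b-3}$, and put
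$$r_u=\max_v\hat h(u,v),\qquad c_v=\max_u\hat h(u,v)/r_u.$$
Then $N^{-b-1}\le r_u\le2N^b$ and $N^{-2b-1}/2\le c_v\le1$.

The matrix $\hat h(u,v)/(r_uc_v)$ has maximum exactly 1 in every row and every column. Multiply row $u$ by $r_u$ and column $v$ by $c_v$. The new hole weights $h(u,v)/(r_uc_v)$ are at most 1, and are within $2/N$ of that matrix.

So for any $u$ and $v$ there are $y$ and $x$ whose new hole weights satisfy $h(u,y)\ge1/2$ and $h(x,v)\ge1/2$. Lemma 1(b) gives $w_{uv}\le8$. Rounding the factors up to powers of 2 leaves $h\le1$ and $w\le32$.

The same construction with $\hat h=h$ needs no assumption on the matrix, and proves the first claim. ∎

### 3.3. Augmentation.

**Lemma 6.** *Suppose the entries of $B'$ and the hole weights $h(u,v)$ of $B$ are at most $N$. Let $d$ be an integer-valued function that increases along each arc of the digraph by at most the length of the arc. Then, after step 4, all these quantities are at most $N^3$.*

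*Proof.* For $0\le s\le1/2$, multiply row $u$ by $N^{sd(u)}$ and column $v$ by $N^{-sd(v)}$. The entries and hole weights become
$$w^s_{uv}=w_{uv}N^{s(d(u)-d(v))},\qquad h^s(u,v)=h(u,v)N^{s(d(v)-d(u))}.$$
If $d(u)-d(v)=j\ge0$, the length of the arc $v\to u$ shows that $w_{uv}\le N^{3-j}$. Hence
$$w^s_{uv}\le N^{3-j/2}.\tag3$$
Entries with $j<0$ decrease. So all entries stay at most $N^3$.

Call $d(v)-d(u)$ the *rise* of the pair $(u,v)$. If the rise is at most 1, then $h^s(u,v)\le N^{3/2}$. If it is at least 2, there is no arc $u\to v$, so $h(u,v)<N^{-22}$. In particular,
$$h^s(u,v)\le N^{-9}\quad\text{when the rise is between 2 and 25.}\tag4$$

We claim that if all values $h^s(x,y)$ are at most $N^3$, then $h^s(u,v)\le1$ for every pair of rise at least 26. The claim shows that $\max h^s$ never lies in $(N^{3/2},N^3]$. Since $\max h^s$ is continuous in $s$ and at most $N$ at $s=0$, the lemma follows.

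To prove the claim, write $h^s(u,v)$ as the total weight of the pairs $(M,M')$ of Lemma 1(c), in the scaled matrix $B$. The path of such a pair is
$$u=u_1,\ v_1,\ u_2,\ \dots,\ u_k,\ v_k=v,$$
where $u_iv_i\in M$ and $u_{i+1}v_i\in M'$. There are three cases.

*Case 1: $M$ contains an edge $xy$ of rise at least 2.* The probability that $M$ contains $xy$ does not depend on the scaling, and equals $w_{xy}h(x,y)\le N^{-21}$. These pairs therefore have total weight at most $n^2N^{-21}N^3$.

Outside Case 1, let $i$ be the first index with $d(v_i)\ge d(u)+2$. Then $i>1$.

*Case 2: $d(v_i)\le d(u)+25$.* Here $i<k$. The path uses the edge $u_{i+1}v_i$ of $M'$, and (4) applies to $(u,v_i)$. By Lemma 1(c), summed over the possible edges, these pairs have total weight at most $n^2N^{-9}N^3N^3$.

*Case 3: $d(v_i)\ge d(u)+26$.* Here
$$d(u_i)\ge d(v_i)-1\ge d(u)+25\ge d(v_{i-1})+24.$$
By (3), the edge $u_iv_{i-1}$ of $M'$ has weight at most $N^{-9}$. By Lemma 1(c), these pairs have total weight at most $n^2N^3N^{-9}N^3$.

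The three bounds sum to less than 1. ∎

**Lemma 7.** *Given a good scaling of $B$, a fast algorithm finds a good scaling of $B'$.*

*Proof.* Step 4 multiplies $\rho$ by $N^{D/2}$. By Lemma 6 and (1), the new value is at most $N^{12}$. The same holds with any positive integer at most $\operatorname{dist}(v_0,u_0)$ in place of $D$. As $\rho>0$, this distance is finite, and
$$D\le2(t+12),\qquad\text{where }t=\log_N(1/\rho).$$

For a lower bound on $D$, take a shortest path from $v_0$ to $u_0$. An entry arc of length $\ell$ has $w\ge N^{2-\ell}$, and a hole arc has $h\ge N^{-23}$. Use Lemma 1(b) to merge consecutive hole arcs into one. Each merge loses a factor 2, which the factor $N^2$ of the intervening entry absorbs. What remains is a term of (1), so $\rho\ge N^{-23D}$.

Thus $D\ge t/23$, and step 4 replaces $t$ by at most $\frac{45}{46}t$.

By Lemma 6, the matrix $B$ is now 3-good, so step 5 can be performed. Scaling the rows and columns of $B$ does not change $\rho$. Dividing $u_0$ and $v_0$ adds $O(1)$ to $t$. Each round therefore gives
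$$t_{\rm new}\le\tfrac{45}{46}\,t+O(1).$$
Initially $t\le N^{O(1)}$, so after $O(\log N)$ rounds $\rho\ge N^{-O(1)}$. Each round is fast, by Lemmas 4 and 5 and because shortest paths can be computed in NC.

Now expand $\operatorname{per}(B'-x-y)$ along whichever of $u_0,v_0$ remain. After division by $\operatorname{per}(B)$, we get $O(n^2)$ terms. Each is a product of at most two entries and a hole weight $h(S)$ of $B$ with $|S|\le4$. By Lemma 1(a) the sum is $N^{O(1)}$. Dividing by $\rho$ shows that $B'$ is $O(1)$-good, and Lemma 5 makes it good.

It remains to keep the scale factors short over many augmentations. Write them as $2^{\sigma_u}$ on rows and $2^{-\sigma_v}$ on columns. All nonzero entries and hole weights of unscaled submatrices of the input lie in $[2^{-L},2^L]$, for some $L=N^{O(1)}$ with $2^L>N$. Scaling multiplies each of them by $2$ to the power of a difference of two values of $\sigma$.

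Suppose two consecutive values of $\sigma$, in sorted order, differ by more than $2L$. In a good scaling, a nonzero quantity spanning this gap must be scaled down. It stays below 1 when all such gaps are shortened to $2L$. We shorten these gaps, and translate $\sigma$ so that its minimum is zero. This preserves goodness and leaves $0\le\sigma\le4nL$. ∎

### 3.4. Running Time.

Polynomially many fast subroutines are used in all, so their total error can be made smaller than $\varepsilon$.

*Proof of Theorem 1.* Draw $M$ from $\mu_W$, and let $B$ be the submatrix on the matched rows and columns. A given $B$ occurs with probability $\operatorname{per}(B)/Z(W)$. Each square submatrix arises as $B-u-v$ in at most $n^2$ ways. Therefore the hole weights of $B$ satisfy
$$\mathbb E\sum_{u,v}h(u,v)\le n^2.$$
By Markov's inequality, $B$ is $O(1)$-good except with probability $N^{-2}$. Make it good by Lemma 5.

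Find a perfect matching $M_0$ by [18]. The paths of $M\cup M_0$ pair the unmatched rows with the unmatched columns. Add these pairs to $B$ one at a time. Every intermediate matrix has positive permanent, because the paths are disjoint augmenting paths for $M$. So Lemma 7 applies at each step.

The expected number of steps is $\kappa(W)+o(1)$. At the end we have a good scaling of $W$, which Lemma 4 solves. ∎

*Proof of Theorem 2.* Compute good scalings from the leaves upward, treating the nodes of each level in parallel. A $1\times1$ leaf is trivial, Lemma 5 handles the other leaves, and Lemma 7 handles deletions.

At a block triangular node, start from good scalings of the diagonal blocks. Multiply the rows of the $i$th block by $2^{iR}$ and its columns by $2^{-iR}$. This leaves the diagonal blocks unchanged. For a suitable $R$ with $|R|=N^{O(1)}$, it makes every other entry at most $N^{-5}$.

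Call the result $B$. Lemma 1(a), applied to each block, gives
$$Z(N^3B)\le e\,(1+N^{-2})^{n^2}\operatorname{per}(N^3B)\le e^2\operatorname{per}(N^3B).$$
So $B$ is 4-good. Apply Lemma 5 and shorten the scale factors as in Lemma 7. At the root, apply Lemma 4. ∎

**The two ratios.** The function $f(s)=\ln\big(Z(e^sW)/\operatorname{per}(e^sW)\big)$ is convex and nonnegative, and $f'(s)=-\kappa(e^sW)$. Hence
$$\kappa(3W)\le\ln\big(Z(W)/\operatorname{per}(W)\big).\tag5$$

Let $A$ be a 0-1 matrix with Jerrum–Sinclair ratio $R=\sum_{u,v}h(u,v)$. Lemma 1(a) and (5) give $\kappa(3RA)\le1$.

Let $\mathcal B(A)=\prod_i(r_i!)^{1/r_i}$ be Bregman's upper bound on the permanent, where the $r_i$ are the row sums. It also bounds the permanent of every square submatrix. So there are at most $\binom nj^2\mathcal B(A)$ matchings of size $n-j$, and $Z(n^2A)\le e\,n^{2n}\mathcal B(A)$. By (5),
$$\kappa(3n^2A)\le1+\ln\big(\mathcal B(A)/\operatorname{per}(A)\big).$$

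Thus both ratios bound the same parameter. Huber's upper bound is at least $\mathcal B(A)$, so the parallel time in Theorem 1 depends only logarithmically on his expected number of trials.

## 4. Arbitrary Matrices.

We now prove Theorem 3. Let $E$ be the support of $A$, and put $c_e=\ln a_e$. Let $\mathcal D$ be the set of doubly stochastic matrices supported on $E$, and let $\mathcal H(x)=-\sum_ex_e\ln x_e$. On $\mathcal D$ we have $0\le\mathcal H\le n\ln n$.

For $\theta\in\mathbb R^E$, define the convex function
$$U(\theta)=\ln Z(e^\theta)+\max_{x\in\mathcal D}\big[\langle c-\theta,x\rangle+\gamma\mathcal H(x)\big].$$
Write the weight of each perfect matching as $e^{\langle\theta,M\rangle}e^{\langle c-\theta,M\rangle}$. This shows that $U(\theta)\ge\ln\operatorname{per}(A)$ for every $\theta$.

We minimize $U$ over the convex set
$$\mathcal K=\Big\{\theta:\ \theta_e\ge-2\ln N\text{ for all }e,\quad\sum_ve^{\theta_{uv}}\le5/\gamma^2\text{ for every row }u\Big\},$$
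whose $\ell_\infty$ diameter is $O(\log N)$.

**Lemma 8.** $\min_{\mathcal K}U\le\ln\operatorname{per}(A)+O(1+\gamma n\log N)$.

*Proof.* For a scaling $W$ of $A$, let
$$\Phi(W)=\ln Z(W)-(1-\gamma)\ln\operatorname{per}(W).$$
Since $Z(W)\ge1$, we have $\Phi(W)\ge(1-\gamma)\ln(Z(W)/\operatorname{per}(W))\ge0$.

As a function of the logarithms of the scale factors, $\Phi$ has bounded Hessian. Its partial derivative at a vertex $z$ is $\gamma-m_z$, where $m_z$ is the probability under $\mu_W$ that $z$ is unmatched.

Take the scaling from the first claim of Lemma 5 and multiply it by $n^2$. By Lemma 1(a), it has $\Phi\le1+\gamma n\ln(8n^3)$. Gradient descent from this point decreases $\Phi$ and drives the gradient to zero. Hence some scaling $W$ has all $m_z\ge\gamma/2$ and
$$\ln\big(Z(W)/\operatorname{per}(W)\big)=O(1+\gamma n\log N).$$

Under $\mu_W$, a row $u$ and a column $v$ are both unmatched with probability at least $m_um_v$. To see this, take $M$ missing $u$ and $M'$ missing $v$, and swap the component of $u$. The path from $u$ enters columns only by edges of $M'$, so it avoids $v$. After the swap, $M'$ misses both vertices.

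It follows that $w_{uv}m_um_v\le\mu_W(uv\in M)$. So the row sums of $W$ are at most $4/\gamma^2$.

Put $\theta_e=\ln\max(w_e,N^{-2})$. Then $\theta\in\mathcal K$, and
$$Z(e^\theta)\le(1+N^{-2})^{n^2}Z(W)\le eZ(W).$$
For $x\in\mathcal D$ we have
$$\langle c-\theta,x\rangle\le\langle c-\ln w,x\rangle=\ln\operatorname{per}(A)-\ln\operatorname{per}(W).$$
Adding these estimates to $\gamma\mathcal H\le\gamma n\ln n$ proves the lemma. ∎

**Lemma 9.** *On $\mathcal K$, the gradient of $U$ is $O(n/\gamma^2)$-Lipschitz from $\ell_\infty$ to $\ell_1$.*

*Proof.* The function $\gamma\mathcal H$ is $(\gamma/n)$-strongly concave on $\mathcal D$ in the $\ell_1$ norm. So the second term of $U$ has an $(n/\gamma)$-Lipschitz gradient.

The Hessian of the first term is the covariance matrix of a matching with weights $e^\theta$. Let $M$ and $M'$ be independent such matchings. Given their union, the components are swapped independently and fairly. Writing $|K|$ for the number of vertices of a component $K$, we get
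$$2\operatorname{Var}\langle z,M\rangle=\mathbb E\langle z,M-M'\rangle^2\le\|z\|_\infty^2\,\mathbb E\sum_K|K|^2.$$

Explore the component of a fixed vertex as in Lemma 3. Every second query concerns a row. Whatever has been revealed, that row is unmatched in the queried matching with probability at least $1/(1+5/\gamma^2)$. So the component has expected size $O(\gamma^{-2})$. Summing over vertices gives $\mathbb E\sum_K|K|^2=O(n/\gamma^2)$. ∎

*Proof of Theorem 3.* We first show that $U$ and its gradient can be computed fast, to any inverse polynomial accuracy. Lemma 4 handles the first term.

For the second term, restrict $x$ to multiples of $N^{-C}$. By integrality of the transportation polytope, the maximizer has a feasible grid point within $N^{-C}$ in each coordinate. By strong concavity, a nearly optimal grid point is close to the maximizer.

The grid problem is a bipartite minimum cost flow problem with polynomially many unit-capacity edges. The parallel edges representing $e$ carry the successive increments of its convex cost. After rounding, the costs are polynomially bounded integers. The standard reduction turns this into a minimum weight perfect matching problem, which has a fast algorithm [18].

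Linear minimization over $\mathcal K$ is also fast, since it separates over rows. For the objective $\langle g,\theta\rangle$, a minimizer is given by $e^{\theta_{uv}}=\max(N^{-2},-s_ug_{uv})$. Here $s_u\ge0$ makes the row constraint tight if that row has a negative coefficient.

Now run the Frank–Wolfe method [5, 10] from any point of $\mathcal K$. At step $i$, move a fraction $\eta_i=2/(i+2)$ of the way to the minimizer of the estimated linearization. By convexity and Lemma 9, the gap $\delta_i=U(\theta_i)-\min_{\mathcal K}U$ satisfies
$$\delta_{i+1}\le(1-\eta_i)\delta_i+O(\eta_i^2n\gamma^{-2}\log^2N)+\eta_i,$$
where the last term covers the numerical and sampling errors. Induction gives
$$\delta_i\le1+O(n\gamma^{-2}\log^2N/i).$$

After $\lceil\gamma^{-3}\rceil$ steps, output an estimate of $U(\theta_i)$. Lemma 8 and the bound $U\ge\ln\operatorname{per}(A)$ give the stated accuracy. ∎

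It remains open whether every matrix can be solved in polylogarithmic time. Lemma 7 treats one augmenting path at a time, and we do not know how to treat many competing paths together. It would also suffice, for counting, to improve the error of Theorem 3 to $n^{1-\delta}$ in polylogarithmic time for some fixed $\delta>0$. Applying such an algorithm to a direct sum of polynomially many copies of $A$ would give a $1\pm\varepsilon$ approximation.
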